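\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ad}{\operatorname{ad}}
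\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\reg}{{\rm reg}}

\begin{document}

\title{Heat trace asymptotics on generic sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the sub-Laplacian of a compact smooth sub-Riemannian manifold which need not be equiregular. For an open dense set of distributions, in every rank and dimension, we prove that the heat trace has a complete short time expansion, we determine its leading term, and we show that $\log t$ occurs to the first power at most. For all distributions outside a set of infinite codimension, we prove a complete expansion in rational powers of $t$ and integer powers of $\log t$. An example shows that the exceptional set is not empty. The proofs rest on an expansion of the heat kernel on the diagonal which is uniform in space and needs only the H\"ormander condition.

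\medskip
\noindent Mathematics Subject Classification: 53C17, 35K08, 58J50, 58A30, 41A60.

\noindent Keywords: sub-Riemannian geometry, heat trace, Weyl law, transversality, resolution of singularities.
\end{abstract}

\section{Introduction and main results}

Inahama and Taniguchi \cite{IT} proved that, on a compact equiregular sub-Riemannian manifold of Hausdorff dimension $\nu$,
\begin{equation}\label{eq.IT}
{\rm Trace}(e^{t\Delta/2})\sim t^{-\nu/2}(c_0+c_1t+c_2t^2+\cdots)\qquad\mbox{as }t\searrow0,
\end{equation}
and deduced that the spectral zeta function is meromorphic. Equiregularity is a real restriction. Already in dimension three, a Martinet surface cannot be removed by a small perturbation. It is therefore natural to ask what replaces \eqref{eq.IT} for a typical smooth distribution, and how rare the distributions with no expansion are. This paper answers these two questions.

We first fix the setting. Let $M$ be a compact connected smooth manifold of dimension $d$, and let $\cD\subset TM$ be a smooth distribution of constant rank $n\ge2$. Denote by $\cD_k(x)$ the span at $x$ of the brackets of length at most $k$ of sections of $\cD$. The least $k$ with $\cD_k(x)=T_xM$ is the \emph{step} at $x$, and the H\"ormander condition says that it is finite everywhere. Assume this condition, and take a smooth metric $g$ on $\cD$ and a smooth volume $\mu$ on $M$. Let $\Delta={\rm div}_\mu\nabla^{\cD}$, and let $p_t(x,y)$ be the kernel of $e^{t\Delta/2}$ with respect to $\mu$. We study
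\[
Z(t)={\rm Trace}(e^{t\Delta/2})=\int_Mp_t(x,x)\,\mu(dx).
\]

Let $\ff=\bigoplus_{k\ge1}\ff_k$ be the free Lie algebra on $e_1,\dots,e_n$, graded by length. Put $m_k=\dim\ff_k$ and $d_k=m_1+\dots+m_k$. Define two integers, which depend only on $n$ and $d$, by
\begin{equation}\label{def.nu}
r=\min\{k\mid d_k\ge d\},\qquad \nu=\sum_{k<r}km_k+r(d-d_{r-1}).
\end{equation}
Let $M_\reg$ be the open set where $\dim\cD_k(x)=\min(d_k,d)$ for all $k$. When it is not empty, its Hausdorff dimension is $\nu$.

A local frame $V_1,\dots,V_n$ of $\cD$ determines a Lie algebra homomorphism $u\mapsto V_u$ from $\ff$ to vector fields, with $e_i\mapsto V_i$. For $(x,\xi)\in T^*M$ define $h_k(x,\xi)\in\ff_k^*$ by $\la h_k(x,\xi),u\ra=\la\xi,V_u(x)\ra$. We call $\cD$ \emph{transversal} if, for every $k$, zero is a regular value of $h_{\le k}=(h_1,\dots,h_k)$ on $\{\xi\ne0\}$. This does not depend on the frame, since the maps $h_{\le k}$ of two frames are smooth matrix multiples of each other.

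\begin{theorem}\label{tm.generic}
{\rm (i)} The transversal distributions satisfy the H\"ormander condition. They form an open dense set, for the $C^\infty$-topology, among all distributions of rank $n$ on $M$.

{\rm (ii)} If $\cD$ is transversal, then for every $g$ and $\mu$ there are real constants $a_j,b_j$ such that
\begin{equation}\label{eq.generic}
Z(t)\sim t^{-\nu/2}\sum_{j\ge0}\Bigl(a_j+b_j\log\frac1t\Bigr)t^{j/2}\qquad\mbox{as }t\searrow0 .
\end{equation}

{\rm (iii)} If $d=d_r$ and $M_\reg\neq M$, then $b_0>0$, and $b_0$ is given by \eqref{eq.b0} below. In all other cases $b_0=0$ and
\[
a_0=\int_{M_\reg}c_0(x)\,\mu(dx)\in(0,\infty),\qquad\mbox{where } c_0(x)=\lim_{t\searrow0}t^{\nu/2}p_t(x,x).
\]
\end{theorem}

Thus the singularities of a generic distribution never change the leading power of $t$. They add a logarithm to the leading term exactly when $d$ is the dimension of a free nilpotent Lie algebra on $n$ generators.

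Our second theorem goes beyond the generic case. In Definition \ref{df.tame} we introduce a local property of $\cD$ called \emph{tameness}. Let $J^m$ be the vector space of $m$-jets at $0$ of $n$-tuples of vector fields on $\R^d$.

\begin{theorem}\label{tm.tame}
{\rm (i)} Suppose that $\cD$ is tame at every point. Then for every $g$ and $\mu$ there are a rational $\gamma>0$, an integer $\ell\ge1$ and real constants $c_{jk}$, with some $c_{0k}\neq0$, such that
\begin{equation}\label{eq.tame}
Z(t)\sim t^{-\gamma}\sum_{j\ge0}\sum_{k=0}^dc_{jk}\,t^{j/\ell}\Bigl(\log\frac1t\Bigr)^k\qquad\mbox{as }t\searrow0 .
\end{equation}

{\rm (ii)} Equiregular germs and real analytic germs of finite step are tame.

{\rm (iii)} Tameness fails only in infinite codimension. More precisely, for all $N$ and $c$ there are $m$ and a real algebraic set $W\subset J^m$ of codimension at least $c$ with the following property. Every smooth frame whose step at $0$ is at most $N$, and whose $m$-jet at $0$ is not in $W$, is tame at $0$.

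{\rm (iv)} For every compact manifold $P$, there is a residual set of smooth families $(\cD^s)_{s\in P}$ of rank $n$ distributions on $M$ in which every member satisfying the H\"ormander condition is tame at every point.
\end{theorem}

Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $-\Delta$, and put $\zeta_\Delta(s)=\sum_{i\ge1}\lambda_i^{-s}$.

\begin{corollary}\label{cor.zeta}
If $\cD$ is transversal, or tame at every point, then $\zeta_\Delta$ extends meromorphically to $\mathbb C$. If $c\,t^{-\gamma}(\log(1/t))^k$ is the leading term of $Z(t)$, then
\[
\#\{i\mid\lambda_i\le\lambda\}\sim\frac{c}{2^\gamma\,\Gamma(\gamma+1)}\lambda^\gamma(\log\lambda)^k\qquad\mbox{as }\lambda\to\infty .
\]
\end{corollary}

An exceptional set cannot be avoided. In Example \ref{ex.flat}, both \eqref{eq.tame} and the meromorphic continuation fail for a smooth plane field on the three-torus. What survives on \emph{every} compact sub-Riemannian manifold is Theorem \ref{tm.diag}, a complete expansion of $p_t(x,x)$ which is uniform across the singular set.

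We now compare these results with earlier ones. In the equiregular case the leading term is due to M\'etivier \cite{Me}. Expansions of $p_t(x,x)$ at a fixed point were obtained by Ben Arous \cite{BA} and Takanobu \cite{Ta}; see also \cite{CHT1}. The closest work is that of Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT2}, who also allow the rank to vary. They give a complete expansion of $Z(t)$ for two classes of singular structures. In the first, the singular set is stratified by equisingular submanifolds and $\cD$ is locally diffeomorphic to its nilpotent approximation at each singular point \cite[Theorem II.1]{CHT2}. The second is the real analytic class \cite[Theorem II.2]{CHT2}. They also treat the Baouendi--Grushin and Martinet cases in detail, and they show that flat coefficients can produce exotic Weyl laws.

The analytic case of Theorem \ref{tm.tame} is thus theirs, and Example \ref{ex.flat} follows their idea. Real analytic structures form a meagre set, however. Theorems \ref{tm.generic} and \ref{tm.tame}(iii),(iv) assume neither analyticity nor a normal form, and to our knowledge they are new. Theorem \ref{tm.generic} also determines the exponents and the power of the logarithm, which the general analytic theorem leaves unspecified.

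Our proof is analytic rather than probabilistic, and it borrows several ideas. We lift to a free nilpotent group as Rothschild and Stein \cite{RS} did, and we locate the diagonal by a factorization used in \cite{Ta,IT}. The result is expressed through the volume polynomial of Nagel, Stein and Wainger \cite{NSW} and a point of a Grassmannian. Mohsen \cite{Mo} used the same point to describe all tangent cones, related it to the non-uniformity of heat kernel asymptotics, and announced applications to the Weyl law. A transversality theorem for the degeneracy loci of a distribution was proved by Kazarian and Shapiro \cite{KS} for certain pairs $(n,d)$; we need, and prove, one for all pairs. The passage from a resolution of singularities to an expansion is classical \cite{At}, and the notion of a property holding outside infinite codimension is Tougeron's \cite{To}.

The paper is organized as follows. Section 2 recalls the free nilpotent group and its heat kernel. Section 3 contains the local facts on vector fields. The uniform expansion is proved in Section 4. Sections 5 and 6 prove Theorems \ref{tm.generic} and \ref{tm.tame}, respectively. Section 7 gives examples.

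\section{Free nilpotent Lie group and its heat kernel}

Fix $N\ge1$ and put $\fg=\ff_{\le N}=\ff_1\oplus\dots\oplus\ff_N$. We regard $\fg$ both as a subspace of $\ff$ and as the nilpotent quotient $\ff/\ff_{>N}$. The latter is a Lie group under the Baker--Campbell--Hausdorff product. Choose a homogeneous basis $\{e_I\}$ of $\fg$ containing the generators, and declare it orthonormal. Write $|I|$ for the degree of $e_I$ and $u^I$ for the coordinates. Lebesgue measure is a Haar measure. Set
\[
\sigma_\ve e_I=\ve^{|I|}e_I,\qquad Q=\sum_I|I|,\qquad\|u\|=\sum_I|u^I|^{1/|I|}.
\]
The left-invariant vector field generated by $e_i$ is
\begin{equation}\label{eq.Y}
Y_i(u)=\frac{\ad u}{1-e^{-\ad u}}\,e_i \pmod{\ff_{>N}} .
\end{equation}
It is divergence free, and $\ve Y_i(\sigma_\ve v)=\sigma_\ve Y_i(v)$.

The heat kernel of $\cA_0=\frac12\sum_iY_i^2$ has the form $q_t(u)=t^{-Q/2}q(\sigma_{1/\sqrt t}u)$, where $q$ is a symmetric probability density in the Schwartz space $\cS(\fg)$ \cite[Chapter 1]{FS}. In particular $q(0)=\int q_{1/2}^2\,du>0$. Since $\sigma_{-1}$ is an automorphism preserving $\cA_0$, we have $q\circ\sigma_{-1}=q$. For $k\le N$, the marginal $q^{(k)}$ of $q$ on $\ff_{\le k}$ is the corresponding density for step $k$.

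Below, objects depend smoothly on a parameter $x$ in an open set $U\subset\R^d$. For $j\in\Z$, let $\cS_j$ be the space of functions
\[
k(t,x,u)=t^{(j-Q)/2}a(x,\sigma_{1/\sqrt t}u),\qquad a\in C^\infty(U,\cS(\fg)).
\]
We call $a$ the \emph{profile} of $k$.

\begin{lemma}\label{lm.duhamel}
If $j\ge1$ and $f\in\cS_{j-2}$, then $k(t)=\int_0^tf(s)*q_{t-s}\,ds$ belongs to $\cS_j$ and satisfies $(\p_t-\cA_0)k=f$.
\end{lemma}

\begin{proof}
Let $b$ be the profile of $f$ and put $b_s=s^{-Q/2}b\circ\sigma_{1/\sqrt s}$. By scaling, $k$ has the required form with profile $\int_0^1s^{j/2-1}\,b_s*q_{1-s}\,ds$. For $s\le1/2$, $q_{1-s}$ stays bounded in $\cS(\fg)$ and $|b_s|$ has bounded moments of every order. For $s\ge1/2$ the roles are exchanged. The group law is polynomial, so left and right translation by $w$ act on $\cS(\fg)$ with bounds polynomial in $w$. Hence the profile lies in $\cS(\fg)$ and depends linearly and continuously on $b$. The equation is Duhamel's formula.
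\end{proof}

Give $u^I$ the weight $|I|$ and $\p/\p u^I$ the weight $-|I|$. A differential operator with smooth coefficients near $0$ has \emph{weight at least} $w$ if every term of its Taylor expansion has weight at least $w$. Such lower bounds add under composition and are preserved by transposition. An operator with polynomial coefficients which is homogeneous of weight $w$ maps $\cS_j$ to $\cS_{j+w}$. If $L$ has weight at least $w$ and $k\in\cS_j$, then on compact sets
\begin{equation}\label{eq.weight}
|Lk(t,x,u)|\le Ct^{(j+w-Q)/2}\qquad(0<t\le1).
\end{equation}
Indeed, if $\p^\alpha$ has weight $-w'$, then its coefficient in $L$ is $O(\|u\|^{\max(0,w+w')})$, and $\p^\alpha k\in\cS_{j-w'}$.

Finally, put $\hat a(\eta)=\int e^{\sqrt{-1}\la\eta,v\ra}a(v)\,dv$ for $a\in\cS(\fg)$. For a linear surjection $B\colon\fg\to\R^d$ we have
\begin{equation}\label{eq.slice}
\int_\fg a(v)\delta_0(Bv)\,dv=\frac1{\sqrt{\det BB^*}}\int_{\ker B}a(v)\,dv=\frac1{(2\pi)^d}\int_{\R^d}\hat a(B^*\xi)\,d\xi .
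\end{equation}

\section{Vector fields on $\R^d$}

Let $V_1,\dots,V_n$ be smooth vector fields near $x_0\in\R^d$, of step at most $N$ at $x_0$. Then $B(x)u=V_u(x)$ defines a surjection $B(x)\colon\fg\to\R^d$ for $x$ near $x_0$. For a set $S$ of $d$ basis indices, let $\lambda_S(x)$ be the corresponding minor of $B(x)$, and let $w(S)=\sum_{I\in S}|I|$. For $\ve\ne0$ put
\[
\Lambda(x,\ve)=\Bigl(\sum_S\ve^{2w(S)}\lambda_S(x)^2\Bigr)^{1/2},\qquad K(x,\ve)=\ker\bigl(B(x)\sigma_\ve\bigr)\in\Gr .
\]
Here $\Gr$ is the Grassmannian of subspaces of codimension $d$ in $\fg$. By the Cauchy--Binet formula, $\Lambda^2$ is the determinant of $B\sigma_\ve(B\sigma_\ve)^*$. The Pl\"ucker coordinates of $K(x,\ve)^\perp$ are $(\ve^{w(S)}\lambda_S(x))_S$. Since $\nu\le w(S)\le Nd$,
\begin{equation}\label{eq.crude}
C^{-1}\ve^{Nd}\le\Lambda(x,\ve)\le C\ve^\nu\qquad(0<\ve\le1).
\end{equation}

Let $\Phi_x(u)=e^{V_u}(x)$ be the time-one flow of $V_u$ from $x$. The next lemma is the form of the Rothschild--Stein lifting that we need.

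\begin{lemma}\label{lm.lift}
There are neighborhoods $U$ of $x_0$ and $O$ of $0\in\fg$ such that, for $x\in U$, the map $\Phi_x$ is a submersion on $O$ and the following hold.

{\rm (i)} $\Phi_x(u)-x=\Psi(x,u)B(x)u$, where $\Psi$ is a smooth matrix with $\Psi(x,0)={\rm Id}$ and $\det\Psi>0$.

{\rm (ii)} There are vector fields $R_i(x)$ on $O$, smooth in $x$ and of weight at least $0$, such that $(Y_i+R_i(x))(f\circ\Phi_x)=(V_if)\circ\Phi_x$ for all smooth $f$.
\end{lemma}

\begin{proof}
The submersion property follows from $d\Phi_x(0)=B(x)$. Since $\frac d{ds}e^{sV_u}(x)=(de^{sV_u})_xV_u(x)$, assertion (i) holds with $\Psi=\int_0^1(de^{sV_u})_x\,ds$.

For (ii), variation of constants gives
\[
d\Phi_x(u)w=\int_0^1\bigl((e^{sV_u})_*V_w\bigr)(\Phi_x(u))\,ds .
\]
By Taylor's formula in $s$, the field $(e^{sV_u})_*V_w$ equals $\sum_{k<N}\frac{(-s)^k}{k!}V_{(\ad u)^kw}$ plus an integral of push-forwards of $V_{(\ad u)^Nw}$. Here the brackets are taken in $\ff$. Choose $u=\sigma_\ve v$ and $w=\ve Y_i(u)=\sigma_\ve Y_i(v)$. The remainder is then $O(\ve^{N+1})$. By \eqref{eq.Y},
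\[
\sum_{k<N}\frac{(-\ad v)^k}{(k+1)!}Y_i(v)\equiv e_i\pmod{\ff_{>N}} .
\]
Hence $E_i(x,u)=d\Phi_x(u)Y_i(u)-V_i(\Phi_x(u))$ satisfies $E_i(x,\sigma_\ve v)=O(\ve^N)$ for each $v$. In other words, $E_i$ has weight at least $N$. Apply a smooth right inverse of $d\Phi_x(u)$ to $-E_i$ and call the result $R_i$. Its coefficients have weight at least $N$, and each $\p/\p u^I$ has weight at least $-N$.
\end{proof}

\section{Heat kernel on the diagonal}

In this section only the H\"ormander condition is assumed. We use the standard facts that $p_t$ is smooth and that $P_t=e^{t\Delta/2}$ is a symmetric Markov semigroup, hence a contraction on $L^1(\mu)$ (cf.\ \cite[Section 6]{IT}). Near $x_0\in M$, take a chart and an orthonormal frame $V_1,\dots,V_n$, and write $\mu=\rho\,dx$. Then $\Delta=\sum_i(V_i^2+({\rm div}_\mu V_i)V_i)$.

\begin{theorem}\label{tm.diag}
Let $N$ be at least the step at $x_0$. There are a neighborhood $U$ of $x_0$ and functions $A_j\in C^\infty(U,\cS(\fg))$, with $A_0=q$ and $A_j(x,\sigma_{-1}v)=(-1)^jA_j(x,v)$, such that for every $J\ge0$
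\[
\Bigl|\rho(x)\Lambda(x,\ve)\,p_{\ve^2}(x,x)-\sum_{j=0}^J\ve^j\int_{K(x,\ve)}A_j(x,v)\,dv\Bigr|\le C_J\ve^{J+1}
\]
for all $x\in U$ and $0<\ve\le1$.
\end{theorem}

\begin{proof}
We take $U$ relatively compact in the neighborhood given by Lemma \ref{lm.lift}, so that all estimates are uniform in $x$.

\emph{Step 1: a formal solution on $\fg$.} Put $\tilde V_i=Y_i+R_i(x)$. Let $\cA(x)$ be the transpose, with respect to $du$, of
\[
\frac12\sum_i\bigl(\tilde V_i^2+(({\rm div}_\mu V_i)\circ\Phi_x)\tilde V_i\bigr).
\]
Then $\cA(x)-\cA_0$ has weight at least $-1$. Taylor expansion gives operators $\cA_l(x)$, $l\ge1$, with polynomial coefficients and homogeneous of weight $l-2$, such that $\cA-\sum_{l=0}^L\cA_l$ has weight at least $L-1$ for every $L$. Put $k_0=q_t$, and use Lemma \ref{lm.duhamel} to define $k_j\in\cS_j$ recursively with
\[
(\p_t-\cA_0)k_j=\sum_{l=1}^j\cA_lk_{j-l}.
\]
By induction, the profile $\tilde a_j$ of $k_j$ has parity $(-1)^j$ under $\sigma_{-1}$.

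Take $\chi\in C_0^\infty(O)$ equal to $1$ near $0$. For $L\ge Q$ put $\kappa=\chi\sum_{j\le L}k_j$. The recursion gives
\[
(\p_t-\cA)\sum_{j\le L}k_j=-\sum_{j\le L}\Bigl(\cA-\sum_{l\le L-j}\cA_l\Bigr)k_j ,
\]
and terms containing derivatives of $\chi$ are $O(t^\infty)$. By \eqref{eq.weight}, $(\p_t-\cA)\kappa=O(t^{(L-1-Q)/2})$ uniformly.

\emph{Step 2: comparison with $p_t$.} For $f\in C^\infty(M)$ and $0<s\le t\le1$ set
\[
I(s)=\int\kappa(s,x,u)\,(P_{t-s}f)(\Phi_x(u))\,du .
\]
As $s\searrow0$, $k_0$ is an approximate identity and $\|k_j\|_{L^1}=O(s^{j/2})$. Hence $I(0+)=P_tf(x)$. By Lemma \ref{lm.lift}(ii),
\[
I'(s)=\int\bigl((\p_s-\cA)\kappa\bigr)\,(P_{t-s}f)\circ\Phi_x\,du .
\]
The submersion $\Phi_x$ pushes Lebesgue measure on ${\rm supp}\,\chi$ to a measure with bounded density. Therefore $|I'(s)|\le Cs^{(L-1-Q)/2}\|f\|_{L^1(\mu)}$. Integrate in $s$ and let $f\,d\mu$ tend to the unit mass at $x$. This gives
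\[
\rho(x)p_t(x,x)=\int\kappa(t,x,u)\,\delta_0(\Phi_x(u)-x)\,du+O(t^{(L+1-Q)/2}).
\]

\emph{Step 3: the diagonal.} By Lemma \ref{lm.lift}(i), the fibre $\Phi_x^{-1}(x)$ is $O\cap\ker B(x)$, and $d\Phi_x=\Psi B(x)$ on it. Thus $\delta_0(\Phi_x(u)-x)=(\det\Psi)^{-1}\delta_0(B(x)u)$. Put $t=\ve^2$ and $u=\sigma_\ve v$, and use \eqref{eq.slice}. The last integral becomes
\[
\frac1{\Lambda(x,\ve)}\sum_{j\le L}\ve^j\int_{K(x,\ve)}\frac{\chi}{\det\Psi}(x,\sigma_\ve v)\,\tilde a_j(x,v)\,dv .
\]
Now
\[
\frac{\chi}{\det\Psi}(x,\sigma_\ve v)=\sum_{l\le J}\ve^l\psi_l(x,v)+O(\ve^{J+1}\|v\|^{J+1}),
\]
where $\psi_0=1$ and $\psi_l$ is a polynomial in $v$, homogeneous of weight $l$. Set $A_j=\sum_{l\le j}\psi_l\tilde a_{j-l}$ and take $L=J+Q$. The integrals of a rapidly decreasing function over $K\in\Gr$ are bounded uniformly in $K$, and $\Lambda$ is bounded. The theorem follows.
\end{proof}

The functions $F_j(x,K)=\int_KA_j(x,v)\,dv$ are smooth on $U\times\Gr$. Since $q\ge0$ and $q(0)>0$, the function $F_0$ is positive on the compact space $\Gr$. So we recover the known estimate \cite{NSW,JS}
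\begin{equation}\label{eq.two}
p_{\ve^2}(x,x)\asymp\Lambda(x,\ve)^{-1}\qquad(x\in U,\ \ve\mbox{ small}).
\end{equation}
For $f\in C_0^\infty(U)$, Theorem \ref{tm.diag} and \eqref{eq.crude} give
\begin{equation}\label{eq.trace}
\int f(x)\,p_{\ve^2}(x,x)\,\mu(dx)=\sum_{j\le J}\ve^jT_j(\ve)+O(\ve^{J+1-Nd}).
\end{equation}
Here, by \eqref{eq.slice} and with $h=h_{\le N}$,
\begin{equation}\label{eq.Tj}
T_j(\ve)=\int f(x)\frac{F_j(x,K(x,\ve))}{\Lambda(x,\ve)}\,dx
=\frac1{(2\pi)^d}\iint f(x)\,\hat A_j\bigl(x,\sigma_\ve h(x,\xi)\bigr)\,d\xi\,dx .
\end{equation}
After a partition of unity on $M$, it remains to expand each $T_j$. We use the second expression in Section 5 and the first in Section 6.

\begin{remark}\label{re.equi}
Suppose that $\cD$ is equiregular near $x_0$, of Hausdorff dimension $\nu'$. Then $\lambda_S=0$ when $w(S)<\nu'$, and the $\lambda_S$ with $w(S)=\nu'$ have no common zero. Hence $|\ve|^{-\nu'}\Lambda$ and $K$ extend smoothly across $\ve=0$, the former being positive and even. As $K(x,-\ve)=\sigma_{-1}K(x,\ve)$, each $\ve^jF_j(x,K(x,\ve))$ is even too. This recovers \eqref{eq.IT}.
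\end{remark}

\section{Transversal distributions}

We begin with Theorem \ref{tm.generic}(i). The difficulty is that the brackets at a point cannot always be perturbed independently of one another. We show that this obstruction occurs only in codimension greater than $d$.

Consider a frame $V=(V_1,\dots,V_n)$ near $0\in\R^d$, so that the $V_i(0)$ are linearly independent. Put $n_k=\dim\cD_k(0)$. Let $\fh_k\subset\ff_k$ consist of the components of degree $k$ of those $u\in\ff_{\le k}$ for which $V_u(0)=0$. Then
\begin{equation}\label{eq.hdim}
\dim\fh_k=m_k-(n_k-n_{k-1}),\qquad\sum_{j\le k}\dim\fh_j=d_k-n_k .
\end{equation}
Take a homogeneous basis $z_1,z_2,\dots$ of $\bigoplus_k\fh_k$, ordered by degree. Let $k_1\le k_2$ be the degrees of $z_1$ and $z_2$. Note that $k_1\ge2$.

Fix $k_*$ with $d_{k_*}\ge2d$. By \eqref{eq.hdim}, $k_2\le k_*$. We work with jets of order $m=2k_*$. For $k\le m$, let
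\[
\beta_k\colon J^m\to{\rm Hom}(\ff_{\le k},\R^d),\qquad\beta_k(V)u=V_u(0).
\]

\begin{lemma}\label{lm.subm}
If $k<k_1+k_2$, then $\beta_k$ is a submersion at the jet of $V$.
\end{lemma}

\begin{proof}
Let $\cT$ be the free associative algebra on $e_1,\dots,e_n$, which is the enveloping algebra of $\ff$. For $P\in\cT$, write $P(V)$ for the corresponding differential operator. Complete the $z_i$ to a homogeneous basis of $\ff$ by elements $y_1,\dots,y_p$, placed after all the $z_i$. The vectors $V_{y_i}(0)$ are linearly independent by the definition of $\fh_k$. The ordered monomials in this basis form a basis of $\cT$, by the Poincar\'e--Birkhoff--Witt theorem. Let $\mathcal N$ be the span of the ordered monomials which contain some $z_i$. Call a function $f$ \emph{$j$-admissible} if $P(V)f(0)=0$ for all $P$ of degree at most $j-2$.

\emph{Claim 1. If $P\notin\mathcal N$ is homogeneous of degree $j-1$, then $P(V)f(0)\ne0$ for some $j$-admissible $f$.}

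Add terms of lower degree to each $z_i$ to obtain $\tilde z_i\in\ff$ with $V_{\tilde z_i}(0)=0$. For every $l$, the modified monomials of degree at most $l$ are still a basis of $\cT_{\le l}$. A monomial beginning with some $\tilde z_i$ gives the zero functional at $0$. The functionals $f\mapsto y^\alpha(V)f(0)$ are linearly independent, because the $V_{y_i}(0)$ are. Since $P$ contains some $y^\alpha$ of degree $j-1$, its functional is not in the span of those coming from $\cT_{\le j-2}$. This proves Claim 1.

\emph{Claim 2. Let $0\neq u\in\ff_j$ with $j<k_1+k_2$, and write $u=\sum_iu_ie_i$ in $\cT$. Then some $u_i$ is not in $\mathcal N$.}

Otherwise $u$ is a linear combination of products $z_iP$ of degree $j$, where $P$ is a non-constant ordered monomial. If $P$ contains some $z_{i'}$, then $j<k_1+k_2$ forces $i=i'=1$. In every case, therefore, $z_iP$ is an ordered monomial with at least two factors. But $u$ is a linear combination of monomials with one factor. So $u=0$, a contradiction.

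Now replace a single $V_i$ by $V_i+sfX$, where $X$ is a constant vector field and $f$ is $j$-admissible. Let $u\in\ff_{\le j}$, and let $\sum_iu_ie_i$ be its component of degree $j$. The vector $V_u(0)$ is a combination of terms $(V_{i_1}\cdots V_{i_l}{\rm Id})(0)$ with $l\le j$. In the derivative at $s=0$, only the terms in which $f$ is differentiated $j-1$ times survive. Thus
\begin{equation}\label{eq.var}
\frac d{ds}\Big|_{s=0}V_u(0)=\bigl(u_i(V)f\bigr)(0)\,X .
\end{equation}
Suppose that a non-zero covector $\sum_\alpha dx^\alpha\otimes u^{(\alpha)}$, with $u^{(\alpha)}\in\ff_{\le k}$, annihilates the image of $d\beta_k$. Choose $\alpha$ so that $u^{(\alpha)}$ has the largest degree, say $j$, and take $X=\p/\p x^\alpha$. Then \eqref{eq.var} contradicts Claims 1 and 2.
\end{proof}

\begin{lemma}\label{lm.codim}
The jets of frames with $n_{k_1+k_2-1}<d$ form a finite union of submanifolds of $J^m$ of codimension greater than $d$.
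\end{lemma}

\begin{proof}
Put $l=k_1+k_2-1$ and fix the values $n_1,\dots,n_l$, with $n_l<d$. These values determine $k_1$ and $k_2$. Consider the linear maps $\ff_{\le l}\to\R^d$ which have rank $n_j$ on $\ff_{\le j}$ for all $j\le l$. Modulo the image of $\ff_{\le j-1}$, the block on $\ff_j$ is a $(d-n_{j-1})\times m_j$ matrix of rank $n_j-n_{j-1}$. Hence these maps form a submanifold of codimension
\[
c=\sum_{j\le l}(d-n_j)\dim\fh_j .
\]
By Lemma \ref{lm.subm}, its preimage under $\beta_l$ is a submanifold of the same codimension.

By \eqref{eq.hdim}, $z_1$ contributes at least $d-d_{k_1}+1$ to $c$, and $z_2$ contributes at least $d-d_{k_2}+2$. There are $d_l-n_l-2\ge d_l-d-1$ further $z_i$ of degree at most $l$, and each contributes at least $1$. Therefore
\[
c\ge d+2+d_l-d_{k_1}-d_{k_2}.
\]
The centralizer of $e_1$ in $\ff$ is $\R e_1$, so $\ad e_1$ is injective on $\ff_j$ for $j\ge2$. Thus $m_2\le m_3\le\cdots$, and
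\[
d_l-d_{k_2}=m_{k_2+1}+\dots+m_{k_2+k_1-1}\ge m_3+(d_{k_1}-d_2).
\]
Finally, $m_3=(n^3-n)/3$ and $d_2=n(n+1)/2$ give $m_3-d_2=n(n+1)(2n-5)/6\ge-1$. Hence $c\ge d+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm.generic}(i)]
Since $h_{\le k}$ is linear in $\xi$, we may test regularity on the cosphere bundle, which has dimension $2d-1$. For $k=k_*$, regularity means that there are no zeros, that is, $\cD_{k_*}=TM$. The conditions for $k>k_*$ are then empty. Hence transversality implies the H\"ormander condition, and transversality over a compact subset of $M$ is an open condition.

To prove density, take a compact set inside a chart which carries a frame $V$. Let $\chi$ be a cutoff in the chart, equal to $1$ on a neighborhood $U$ of this set. Put $V^c=V+\chi c$, where $c$ is a small $n$-tuple of polynomial vector fields of degree at most $m$. For each $x\in U$, the map $c\mapsto j^m_xV^c$ is a submersion. By Lemma \ref{lm.codim} and Sard's theorem, for almost every $c$ we have $n_{k_1+k_2-1}=d$ at all points of $U$.

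For $k\le k_*$, let $\cO_k\subset J^m$ be the open set where $\beta_k$ is a submersion. The map $(x,\xi,c)\mapsto h^c_{\le k}(x,\xi)$ is a submersion on the open set where $\xi\ne0$ and $j_x^mV^c\in\cO_k$. So, for almost every $c$, zero is a regular value of $h^c_{\le k}$ on the corresponding slice.

Take $c$ with all these properties. If $h^c_{\le k}(x,\xi)=0$ with $\xi\neq0$, then $n_k<d$ at $x$. Hence $k<k_1+k_2$, and $j^m_xV^c\in\cO_k$ by Lemma \ref{lm.subm}. Thus $V^c$ is transversal over $U$. Now cover $M$ by finitely many such compact sets and perturb on each in turn. By openness, sufficiently small perturbations preserve what has already been achieved.
\end{proof}

We turn to the expansion, starting with an elementary lemma.

\begin{lemma}\label{lm.two}
Let $G\in C^\infty([0,1]^2)$ and $e\in\Z$. As $\ve\searrow0$,
\[
\int_\ve^1\alpha^eG\Bigl(\alpha,\frac\ve\alpha\Bigr)\frac{d\alpha}\alpha\sim\sum_{j\ge\min(0,e)}c_j\ve^j+\log\frac1\ve\sum_{j\ge\max(0,e)}c_j'\ve^j ,
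\]
where $c_j'$ is the coefficient of $\alpha^{j-e}\beta^j$ in the Taylor series of $G(\alpha,\beta)$ at $(0,0)$.
\end{lemma}

\begin{proof}
Taylor's formula, first in $\beta$ and then in $\alpha$, gives
\[
G=\sum_{j<L}\beta^j\varphi_j(\alpha)+\sum_{i<L}\alpha^i\psi_i(\beta)+(\alpha\beta)^L\tilde G
\]
with smooth $\varphi_j,\psi_i,\tilde G$. The last term contributes $O(\ve^{L-|e|}\log(1/\ve))$. The others contribute
\[
\ve^j\int_\ve^1\alpha^{e-j-1}\varphi_j(\alpha)\,d\alpha\qquad\mbox{and}\qquad\ve^{e+i}\int_\ve^1\beta^{-e-i-1}\psi_i(\beta)\,d\beta .
\]
It remains to expand $\varphi_j$ and $\psi_i$ at $0$.
\end{proof}

Write $\omega=(x,\xi)$ for a point of $U\times S^{d-1}$, and $d\omega$ for the product measure.

\begin{proposition}\label{pr.phase}
Let $\cD$ be transversal. Let $a\in C^\infty(U,\cS(\fg^*))$ have compact support in $x$. Then
\[
\iint a(x,\sigma_\ve h(x,\xi))\,d\xi\,dx\sim\ve^{-\nu}\sum_{j\ge0}\Bigl(a_j'+b_j'\log\frac1\ve\Bigr)\ve^j .
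\]
If $d\ne d_r$, then $b_0'=0$. If $d=d_r$, then
\[
b_0'=\int\Bigl(\int_{\ff_{\le r}^*}a(x,\eta,0)\,d\eta\Bigr)\delta_0(h_{\le r}(\omega))\,d\omega .
\]
\end{proposition}

\begin{proof}
Put $\nu_l=\sum_{k\le l}km_k+l(d-d_l)$. Then $\nu_1=d$ and $\nu_{l+1}-\nu_l=d-d_l$, so that $\max_l\nu_l=\nu_r=\nu$. In polar coordinates the integral is $\int_0^\infty\tau^{d-1}H\,d\tau$, where
\[
H=\int a\bigl(x,\tau\ve h_1(\omega),\dots,\tau\ve^Nh_N(\omega)\bigr)\,d\omega .
\]
The range $\tau\le\ve^{-1}$ contributes $\ve^{-d}$ times a smooth function of $\ve$. The range $\tau\ge\ve^{-N-1}$ contributes $O(\ve^\infty)$, because $h(\omega)$ never vanishes.

Fix $1\le l\le N$ and consider $\ve^{-l}\le\tau\le\ve^{-l-1}$. Put $\alpha=(\tau\ve^l)^{-1}$ and $\beta=\ve/\alpha$; both lie in $[\ve,1]$. Then
\[
(\tau\ve^j)^{-1}=s_j:=\alpha^{l-j+1}\beta^{l-j}\quad(j\le l),\qquad\tau\ve^j=\alpha^{j-l-1}\beta^{j-l}\quad(j>l).
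\]
We claim that
\begin{equation}\label{eq.G}
H=G_l(\alpha,\beta)\prod_{j\le l}s_j^{m_j}\qquad\mbox{with }G_l\in C^\infty([0,1]^2).
\end{equation}
By a partition of unity in $\omega$, it suffices to work near one point $\omega_0$. Let $k\ge0$ be the largest integer such that $h_1,\dots,h_k$ vanish at $\omega_0$. By transversality, the components of $h_j$ for $j\le\min(k,l)$ are part of a coordinate system near $\omega_0$. Substitute $h_j=s_j\eta_j$ for these $j$.

If $k\ge l$, the Jacobian of the substitution is the product in \eqref{eq.G}. The new integrand is smooth in $(\alpha,\beta)\in[0,1]^2$, and all its derivatives decrease rapidly in $\eta$. This proves the claim in this case.

If $k<l$, one argument of $a$ is $h_{k+1}/s_{k+1}$, and $|h_{k+1}|$ is bounded below near $\omega_0$. The rapid decrease of $a$ therefore supplies an arbitrary power of $s_{k+1}$. When $k\le l-2$ we have $s_{k+1}\le\alpha\beta$. This absorbs all the negative powers of $\alpha$ and $\beta$ which come from differentiation or from division by $\prod_{k<j\le l}s_j^{m_j}$. When $k=l-1$ we have $s_{k+1}=\alpha$, and only negative powers of $\alpha$ occur. In both cases the contribution to $G_l$ is smooth and vanishes at $\alpha=0$.

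This proves \eqref{eq.G}, and it also shows that
\[
G_l(0,0)=\int\Bigl(\int_{\ff_{\le l}^*}a(x,\eta,0)\,d\eta\Bigr)\delta_0(h_{\le l}(\omega))\,d\omega .
\]
By \eqref{eq.G}, the $l$th range contributes
\[
\ve^{-\nu_l}\int_\ve^1\alpha^{d_l-d}\,G_l\Bigl(\alpha,\frac\ve\alpha\Bigr)\frac{d\alpha}\alpha .
\]
By Lemma \ref{lm.two}, its expansion starts at the power $\ve^{-\max(\nu_l,\nu_{l+1})}$, and its logarithmic terms start at $\ve^{-\min(\nu_l,\nu_{l+1})}$. So $\ve^{-\nu}\log(1/\ve)$ can occur only if $l=r$ and $d_r=d$. Its coefficient is then $G_r(0,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm.generic}(ii),(iii)]
Assertion (ii) follows from \eqref{eq.trace}, \eqref{eq.Tj} and Proposition \ref{pr.phase}. Only $T_0$ contributes to $b_0$, and $b_0=0$ unless $d=d_r$.

Let $d=d_r$. Fourier inversion gives $(2\pi)^{-d}\int\hat q(\eta,0)\,d\eta=q^{(r)}(0)$. Let $\{f_i\}$ be the partition of unity on $M$. Since $\log(1/\ve)=\frac12\log(1/t)$,
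\begin{equation}\label{eq.b0}
b_0=\frac{q^{(r)}(0)}2\sum_i\int f_i(x)\,\delta_0(h_{\le r}(\omega))\,d\omega .
\end{equation}
Each term is computed in its own chart and orthonormal frame. This number is positive if and only if $h_{\le r}$ has a zero with $\xi\neq0$, that is, if and only if $M_\reg\ne M$.

Suppose now that $b_0=0$. In a chart, put $\Lambda_0=(\sum_{w(S)=\nu}\lambda_S^2)^{1/2}$. This function is positive exactly on $M_\reg$. As $\ve\searrow0$, $\ve^\nu/\Lambda(x,\ve)$ increases to $1/\Lambda_0(x)\in(0,\infty]$. The integrals of $\ve^\nu/\Lambda$ stay bounded by \eqref{eq.generic} and \eqref{eq.two}, so $1/\Lambda_0$ is locally integrable. In particular $M_\reg$ has full measure. On $M_\reg$ the limit $c_0(x)$ exists and is positive, by Remark \ref{re.equi}. By \eqref{eq.two} we have $\ve^\nu p_{\ve^2}(x,x)\le C/\Lambda_0(x)$. Dominated convergence gives the formula for $a_0$.
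\end{proof}

\section{Tame distributions}

\begin{definition}\label{df.tame}
A frame of step at most $N$ at $x_0$ is \emph{tame at $x_0$} if there are a neighborhood $\Omega$ of $(x_0,0)$ in $\R^d\times\R$, a smooth manifold $Y$ of dimension $d+1$, and a proper smooth map $\pi\colon Y\to\Omega$ such that:

(a) $\pi$ is a diffeomorphism over $\{\ve\ne0\}$;

(b) each point of $\pi^{-1}\{\ve=0\}$ is the origin of a chart in which each of
\[
\ve\circ\pi,\qquad\det d\pi,\qquad\bigl(\ve^{w(S)}\lambda_S\bigr)_S\circ\pi
\]
is a monomial times a nowhere vanishing smooth function (vector-valued in the last case).
\end{definition}

This is a property of the germ of $\cD$ alone. Indeed, take another frame $V'$ and another integer $N'$ not smaller than the step. For $u\in\ff_k$, the field $V_u'$ is a $C^\infty$-combination of fields $V_v$ with $v\in\ff_{\le\min(k,N)}$. Hence $B'(x)\sigma_\ve=B(x)\sigma_\ve A(x,\ve)$ with $A$ smooth, also at $\ve=0$. By the Cauchy--Binet formula and symmetry, the two families of minors generate the same ideal of smooth functions. Condition (b) depends only on this ideal.

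\begin{proof}[Proof of Theorem \ref{tm.tame}(i)]
We expand $T_j$ for $f$ supported in a small neighborhood of $x_0$. Let $\psi(\ve)$ be a cutoff with small support, equal to $1$ near $0$, and consider
\[
\mathcal M(s)=\int_0^\infty\ve^{s-1}\psi(\ve)T_j(\ve)\,d\ve\qquad(\Re s>Nd).
\]
Pull back the first expression in \eqref{eq.Tj} by $\pi$. By properness, finitely many charts as in (b) cover the support of the integrand. In each chart, $\Lambda\circ\pi$ is the absolute value of a monomial times a positive smooth function. After removal of this monomial the Pl\"ucker vector is smooth and non-zero, so $K\circ\pi$ extends to a smooth map into $\Gr$. Absorbing a unit into one coordinate, we may assume that $\ve\circ\pi=\pm y^a$, with $a\neq0$. By (a), a variable which does not occur in $y^a$ occurs in neither of the other two monomials.

Thus $\mathcal M(s)$ is a finite sum of integrals
\[
\int_{(0,\infty)^{d+1}}\varphi(y)\prod_{i=1}^{d+1}y_i^{a_is+b_i-1}\,dy,\qquad\varphi\in C_0^\infty(\R^{d+1}).
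\]
Here $a_i\ge0$ and $b_i$ are integers, and $b_i=1$ if $a_i=0$. Integrate by parts repeatedly in the variables with $a_i>0$. This continues $\mathcal M$ meromorphically to $\mathbb C$. Its poles have order at most $d+1$ and lie in $\ell^{-1}\Z$, where $\ell$ is any common multiple of the non-zero $a_i$. It also shows that $\mathcal M$ decreases rapidly as $|\Im s|\to\infty$ in vertical strips.

By Mellin inversion and a shift of the contour, $T_j(\ve)$ has a complete expansion in the functions $\ve^{i/\ell}(\log(1/\ve))^k$, with $i\ge-\ell Nd$ and $k\le d$. The integer $\ell$ does not depend on $j$. Now \eqref{eq.trace} gives \eqref{eq.tame}, with a new $\ell$. The expansion is not identically zero, and $\gamma>0$, because $Z(t)\ge C^{-1}t^{-\nu/2}$ by \eqref{eq.crude} and \eqref{eq.two}.
\end{proof}

We use Hironaka's principalization theorem in the following form \cite{Hi,BM,Ko}. Let $\mathcal I$ be a coherent ideal on a smooth algebraic variety $X$ over $\R$, not identically zero on any component. Then there is a proper morphism $\Pi\colon\tilde X\to X$, with $\tilde X$ smooth, which is an isomorphism outside the zero set of $\mathcal I$ and for which $\Pi^*\mathcal I$ is the ideal of a divisor $E$ with simple normal crossings. Locally, the Jacobian of $\Pi$ is a unit times a monomial in the equations of the components of $E$. The same holds for a real analytic ideal near a given point.

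We apply this to the ideal $\mathcal I=(\ve^{1+w(S)}\lambda_S)_S$ on a set where the $\lambda_S$ have no common zero. Its zero set is $\{\ve=0\}$. Since $\ve\circ\Pi$ divides a local generator of $\Pi^*\mathcal I$, it is a monomial times a unit. Hence the three objects in (b), formed with $\Pi$, have the required form.

\begin{proof}[Proof of Theorem \ref{tm.tame}(ii)]
For an equiregular germ take $\pi={\rm id}$; see Remark \ref{re.equi}. For an analytic germ take $\pi=\Pi$.
\end{proof}

A smooth frame has no resolution a priori. We shall obtain one by restricting the resolution of an algebraic family to a smooth graph.

\begin{lemma}\label{lm.induct}
Let $W\subset J^m$ be a non-empty real algebraic set, and put $m'=m+N+1$. There is a real algebraic set $W'\subset J^{m'}$ with ${\rm codim}\,W'>{\rm codim}\,W$ such that the following holds. If a smooth frame $V$ has step at most $N$ at $0$, and if $j_0^mV\in W$ and $j_0^{m'}V\notin W'$, then $V$ is tame at $0$.
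\end{lemma}

\begin{proof}
Identify jets at $0$ with polynomials. Let $W^\circ$ be the set of points where $W$ is non-singular of dimension $\dim W$. The complement $W\setminus W^\circ$ is algebraic of smaller dimension \cite[Section 3.3]{BCR}. Let $\mathcal P\subset J^{m'}$ be the preimage of $W^\circ$. It is the product of $W^\circ$ with the vector space of terms of degree $m+1,\dots,m'$.

For $p\in\mathcal P$, let $\lambda_S(p,x)$ be the minors of the polynomial vector fields $p$ at the point $x$. They are polynomials in $(p,x)$, and they depend only on $j_x^{N-1}p$. Let $X\subset\mathcal P\times\R^d\times\R$ be the Zariski open set where these minors do not all vanish. Let $\Pi\colon\tilde X\to X$ principalize $\mathcal I$, with divisor $E$.

Consider $\tilde X$ and all intersections of components of $E$. The real points of each form a manifold which maps to $\mathcal P$. By the semialgebraic Sard theorem \cite[Chapter 9]{BCR}, the critical values of these finitely many maps form a semialgebraic set of dimension less than $\dim\mathcal P$. Its Zariski closure has the same dimension. Let $W'$ be the union of this closure and the preimage of $W\setminus W^\circ$. Then ${\rm codim}\,W'>{\rm codim}\,W$.

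Let $V$ be as in the statement. Then $p_0=j_0^{m'}V$ belongs to $\mathcal P$, and $(p_0,0,0)\in X$. By Taylor's formula,
\[
V(z)-p_0(z)=\sum_{|\alpha|=m+1}z^\alpha R_\alpha(z),
\]
where the $R_\alpha$ are smooth and $O(|z|^{N+1})$. Let $R_{\alpha,x}$ be the Taylor polynomial of $R_\alpha$ at $x$ of degree $N-1$. Define a polynomial in $z$, depending smoothly on $x$, by
\[
c(x)=\sum_{|\alpha|=m+1}z^\alpha R_{\alpha,x}(z).
\]
Its terms have degrees between $m+1$ and $m+N$, so $p_0+c(x)\in\mathcal P$. Its coefficients are $O(|x|^2)$. Moreover, $p_0+c(x)$ and $V$ have the same $(N-1)$-jet at $x$. Therefore the minors of $V$ are
\begin{equation}\label{eq.graph}
\lambda_S(x)=\lambda_S(p_0+c(x),x).
\end{equation}

Use a product chart of $\mathcal P$ near $p_0$, and put $\Theta=(p-p_0-c(x))\circ\Pi$. On the fibre $\Pi^{-1}(p_0,0,0)$ we have $d\Theta=d(p\circ\Pi)$, because $dc(0)=0$. Since $p_0$ is not a critical value, at each point of this fibre the components of $\Theta$ and the equations of the components of $E$ through that point have independent differentials. By properness, the same is true over a neighborhood of $(p_0,0,0)$.

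For a small neighborhood $\Omega$ of $(0,0)$, let $Y$ be the preimage under $\Pi$ of the graph $\{(p_0+c(x),x,\ve)\mid(x,\ve)\in\Omega\}$. It is the part of $\{\Theta=0\}$ lying over $\Omega$, hence a manifold of dimension $d+1$. The map $\pi=(x,\ve)\circ\Pi\colon Y\to\Omega$ is proper and satisfies (a).

Near a point of $Y$, choose coordinates $(y,\Theta)$ on $\tilde X$ such that the local equations of $E$ are among the $y_i$. Use $(x,\ve,p-p_0-c(x))$ as coordinates on $X$. In these coordinates $\Pi$ preserves the last block of variables. Hence $\det d\pi$ is the restriction to $Y$ of the Jacobian of $\Pi$. Monomials in the equations of $E$ restrict to monomials in $y$. Together with \eqref{eq.graph}, this gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm.tame}(iii),(iv)]
For $c=0$ take $W=J^0$. If a non-empty $W$ has the property in (iii), then so does the set $W'$ of Lemma \ref{lm.induct}, and its codimension is larger. This proves (iii) by induction.

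For (iv), fix $N$ and take $W$ as in (iii) with $c>d+\dim P$. Consider the families for which $M\times P$ can be covered by open sets, each carrying a chart of $M$ and a frame smooth in $(x,s)$, whose $m$-jets in $x$ avoid $W$. This set of families is open. Indeed, $W$ is closed, $M\times P$ is compact, and frames of a nearby family are obtained by projection. It is also dense. Indeed, $W$ is a finite union of submanifolds of codimension greater than $\dim(M\times P)$, so the successive polynomial perturbations used for Theorem \ref{tm.generic}(i) avoid it. The intersection of these open dense sets over all $N$ is the required residual set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.zeta}]
For large $\Re s$ we have
\[
2^s\,\Gamma(s)\zeta_\Delta(s)=\int_0^\infty t^{s-1}(Z(t)-1)\,dt .
\]
The integral over $[1,\infty)$ is entire. The integral over $(0,1]$ is continued term by term, using \eqref{eq.generic} or \eqref{eq.tame}. The Weyl law follows from Karamata's Tauberian theorem.
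\end{proof}

\section{Leading term: Examples}

\begin{example}\label{ex.martinet}
(Generic distributions in low dimensions.) For $n=2$, the numbers $d_k$ are $2,3,5,8,14,\dots$. For $n=3$ they are $3,6,14,\dots$. If $\cD$ is transversal and $M_\reg\neq M$, Theorem \ref{tm.generic} gives the following orders of growth for $Z(t)$.
\[
\begin{array}{c|ccccc}
(n,d)&(2,3)&(2,4)&(2,5)&(3,5)&(3,6)\\ \hline
Z(t)&t^{-2}\log\frac1t&t^{-7/2}&t^{-5}\log\frac1t&t^{-7/2}&t^{-9/2}\log\frac1t
\end{array}
\]

For $(n,d)=(2,3)$, put $\lambda=\det(V_1,V_2,[V_1,V_2])$. The zero set of $\lambda$ is the Martinet surface, and transversality allows $\cD$ to be tangent to it at isolated points. The matrix $(V_1,V_2,[V_1,V_2])$ has rank at least two. Reducing it to ${\rm diag}(1,1,\lambda)$ by smooth invertible factors, we find $\int\delta_0(h_{\le2})\,d\xi=2\delta_0(\lambda)$, where the integral is over $S^2$. Also $q^{(2)}(0)=1/4$ by \cite[Section 7]{IT}. Hence \eqref{eq.b0} reads
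\[
b_0=\frac14\int_M\delta_0(\lambda(x))\,dx ,
\]
the density being computed in local charts. Compare the treatment of the Martinet case in \cite{CHT2}.
\end{example}

\begin{example}\label{ex.flat}
(A smooth distribution with no expansion.) Let $M=(\R/2\pi\Z)^3$, with coordinates $(x,y,z)$. Take a smooth periodic function $\phi(y)$ with values in $[0,1/2]$, vanishing only at $y=0$ and equal to $e^{-1/y^2}$ near $0$. Put $\theta=x-(1-\phi(y))\sin x$, and consider the orthonormal frame
\[
V_1=\p_x,\qquad V_2=\cos\theta\,\p_y+\sin\theta\,\p_z .
\]
With $X=-\sin\theta\,\p_y+\cos\theta\,\p_z$, we have $[V_1,V_2]=\lambda X$, where
\[
\lambda=1-(1-\phi(y))\cos x\asymp(1-\cos x)+\phi(y).
\]
Since $\lambda\ge0$ is smooth, $|\nabla\lambda|\le C\sqrt\lambda$. Hence the $X$-components of the brackets of length three are $O(\sqrt\lambda)$. Where $\lambda=0$, the $X$-component of $[V_1,[V_1,[V_1,V_2]]]$ is $\p_x^2\lambda=1$. So the step is at most four. Every minor which does not contain both $V_1$ and $V_2$ has $w(S)\ge6$. It follows that $\Lambda\asymp\ve^4(\lambda+\ve^2)$, and \eqref{eq.two} gives
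\[
Z(\ve^2)\asymp\ve^{-4}\iint\frac{dx\,dy}{\lambda+\ve^2}\asymp\ve^{-4}\int\frac{dy}{\sqrt{\phi(y)+\ve^2}}\asymp\ve^{-5}\Bigl(\log\frac1\ve\Bigr)^{-1/2}.
\]
In the last step, the set $\{\phi\le\ve^2\}$ gives the lower bound, and splitting the integral at $\phi=\ve$ gives the upper bound.

Thus $Z(t)\asymp t^{-5/2}(\log(1/t))^{-1/2}$, which is incompatible with \eqref{eq.tame}. Moreover, $\zeta_\Delta(s)\asymp(s-5/2)^{-1/2}$ as $s\searrow5/2$. Hence $\zeta_\Delta$ has no meromorphic continuation to a neighborhood of $5/2$.
\end{example}

\end{document}
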